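# Beyond Thomas–Fermi: cubic remainder and a single vortex crystal in fast rotating Bose–Einstein condensates

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

### 1.1 The problem and previous results

For $G>0$, $0<\Omega<1$ and $\omega=(1-\Omega^2)/\Omega^2$, let
$$\mathcal E[\Psi]=\frac12\int_{\mathbb R^2}|(-i\nabla-x^\perp)\Psi|^2+G|\Psi|^4+\omega|x|^2|\Psi|^2,\qquad \|\Psi\|_2=1 .$$
Let $E^{\rm GP}$ be its minimum, and $E^{\rm LLL}$ its minimum over the lowest Landau level $\{f(z)e^{-|z|^2/2}: f\text{ entire}\}$. Let $\Psi^{\rm GP},\Psi^{\rm LLL}$ be any minimizers.

Let $\Lambda\subset\mathbb C$ be the triangular lattice of covolume one, and $\beta=\sum_{k\in\Lambda}e^{-\pi|k|^2}\approx1.1596$. The Thomas–Fermi functional $\frac12\int\beta G\rho^2+\omega|x|^2\rho$ has, at unit mass, the minimizer and minimum
$$\rho^{\rm TF}=\frac{2}{\pi r^2}\Big(1-\frac{|x|^2}{r^2}\Big)_+,\qquad E^{\rm TF}=\frac{\omega r^2}{3},\qquad r=\Big(\frac{4\beta G}{\pi\omega}\Big)^{1/4}.$$
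The regime of interest is $r\gg1$ and, for the GP problem, $E^{\rm TF}\ll1$. For $G=(1-\Omega^2)^{-\delta}$ these conditions mean $\delta>-1$ and $\delta<1$.

The best previous results I know are the following.

* Nguyen and Rougerie [NR] proved $E^\#-1=E^{\rm TF}(1+o(1))$ and weak convergence of the density in this regime, with an implicit constant in place of $\beta$. The upper bound with $\beta$ goes back to Aftalion, Blanc and Nier [ABN].
* Di Fratta and Slastikov [DS] identified the constant as $\beta$, using OpenAI's sharp Gaussian minorant [O]. They also proved Γ-convergence at fixed $G$. Their relative error for the trapped energy is again $o(1)$.
* Cheng [Ch] independently obtained the constant and classified the equality cases on magnetic tori. He proved stability on each fixed compatible torus, and showed that the untrapped problem on a disc of radius $r$ has relative error of order $r^{-1}$. He also showed that a vanishing energy excess per unit area does not force a single crystal.

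These works do not give a next-order expansion of the trapped energy, and they do not locate the vortices of trapped minimizers.

### 1.2 New results

Put
$$\mathcal D^{\rm LLL}=r^{-3},\qquad \mathcal D^{\rm GP}=r^{-3}+\frac{E^{\rm TF}}r+(E^{\rm TF})^2,\qquad 
\gamma=\sum_{n\ge1}\frac{\pi^n}{n\cdot n!}\Big|\sum_{k\in\Lambda}k^ne^{-\pi|k|^2}\Big|^2\approx0.0130 .$$

**Theorem 1 (energy and density).** Let $r$ be sufficiently large and, in the GP case, let $E^{\rm TF}$ be sufficiently small. Then, with absolute constants,
$$E^{\rm LLL}-1=E^{\rm TF}\big(1+O(r^{-3})\big),\qquad 
E^{\rm GP}-1=E^{\rm TF}\Big(1-\frac{9\gamma}{16\beta^2}E^{\rm TF}+O(\mathcal D^{\rm GP})\Big).$$
Moreover, there is a band-limited probability density $\chi_0$, independent of all parameters, such that
$$\big\|\chi_0*|\Psi^\#|^2-\rho^{\rm TF}\big\|_2\le C(\mathcal D^\#)^{1/2}\|\rho^{\rm TF}\|_2 .$$
In the LLL case this density rate $r^{-3/2}$ is optimal.

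Thus the gradient correction, which would have relative size $r^{-2}$, vanishes. At fixed $G$ we obtain
$$E^{\rm GP}=1+\frac23\sqrt{\frac{\beta G\omega}{\pi}}-\frac{\gamma}{4\pi\beta}G\omega+O(\omega^{5/4}).$$

Let $\Theta=f(z)e^{-\pi|z|^2/2}$ be the Abrikosov state: $f$ is entire with simple zeros exactly on $\Lambda$, and $|\Theta|^2$ is $\Lambda$-periodic with mean one.

**Theorem 2 (a single crystal).** Fix $t<1$ and put $\kappa=(r^2\mathcal D^\#\log r)^{1/2}$. If $r\ge2$ and $\kappa\le c_t$, there is one rigid motion $\Phi$ such that
$$\sup_{|x|\le tr}\left|\frac{|\Psi^\#(x)|}{\sqrt{\rho^{\rm TF}(x)}}-\big|\Theta\big(\Phi(x/\sqrt\pi)\big)\big|\right|\le C_t\kappa .$$
All zeros of $\Psi^\#$ in $B_{tr}$ lie in discs of radius $C_t\kappa$ centred on the lattice $\sqrt\pi\,\Phi^{-1}\Lambda$. On the boundary of each such disc centred in $B_{tr}$, $\Psi^\#$ has degree one. In the LLL case each of these discs therefore contains exactly one zero.

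For LLL we have $\kappa=\sqrt{\log r/r}$, so the whole regime is covered. For GP we have $\kappa\to0$ when $G=o(r/\log r)$. This includes fixed $G$ and all $-1<\delta<1/3$.

**Theorem 3 (vortex density).** For $\varphi\in C_c^\infty(B_1)$, as $r\to\infty$,
$$\sum_{\Psi^{\rm LLL}(z)=0}\varphi(z/r)=\frac1\pi\int\varphi(x)\Big(r^2-\frac1{(1-|x|^2)^2}\Big)dx+O_\varphi\Big(\sqrt{\tfrac{\log r}{r}}\Big).$$

This inhomogeneous correction was predicted in [WBP, ABD]. Its justification, even in a weak sense, is raised as a hard problem in [NR].

I do not determine the coefficient of $r^{-3}$, and I do not prove single-crystal order for GP when $1/3\le\delta<1$.

### 1.3 Cited results and method

Write $\hat f(k)=\int fe^{-2\pi ik\cdot x}$, $g(k)=e^{-\pi|k|^2}$ and $s(k)=\frac{\sqrt3}2|k|^2$. The shortest nonzero vectors of $\Lambda$ have $s=1$.

* **(C)** [O, Theorem 1.2]. There is a real radial Schwartz function $f$ with $f\le g$ and $\hat f\ge0$, such that $f=g$ and $\hat f=0$ on $\Lambda\setminus\{0\}$.
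* **(Q)** [Ch, Proposition 4.3], derived there from the estimates of [O]. One can choose $f$ so that also $\min(g-f,\hat f)\ge ce^{-Cs}\operatorname{dist}(s,\{1,2,3,\dots\})^2$.
* **(B)** [B]. A nonnegative $C^{2M}$ function on an interval is a sum of two squares of $C^M$ functions.
* **(R)** [FJM, Theorem 3.1]. For a disc $B$ and $y\in H^1(B;\mathbb R^2)$ there is $Q\in SO(2)$ with $\|\nabla y-Q\|_2\le C\|\operatorname{dist}(\nabla y,SO(2))\|_2$, where $C$ is absolute.
* **(L)** [NR, Lemma B.2]. If $\lambda>1$ is the Lagrange multiplier of $\Psi^{\rm GP}$, then $G\|\Psi^{\rm GP}\|_\infty^2\le C\lambda(\lambda-1)^{1/2}$.

Results (C) and (Q) come from recent preprints, whose numerical estimates I have not re-verified. The LLL part of Theorem 1 uses only (C) and (B). The other statements also use (Q).

Combining (C) with Fourier self-duality of translation overlaps is the idea of [DS, Ch]; for the self-duality see also [Ha]. There are two new steps here. The first is a weighted sum-of-squares identity that is accurate to fourth order in density gradients (§3). The second is a pointwise rigidity estimate in the whole plane (§4).

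## 2. Preliminaries

### 2.1 Scaling

Put
$$R=\frac r{\sqrt\pi},\qquad \varepsilon=\frac{3E^{\rm TF}}{8\beta},\qquad a(x)=1-\frac{|x|^2}{R^2},\qquad \psi(x)=\frac{\Psi(\sqrt\pi x)}{\sqrt{\rho^{\rm TF}(0)}}.$$
Let $\mathcal A=\pi^{-1/2}(\partial_{\bar z}+\pi z/2)$ and $\mathcal N=\mathcal A^*\mathcal A$, whose spectrum is $\{0,1,2,\dots\}$. The constraint becomes $\int|\psi|^2=\int a_+=\pi R^2/2$, and
$$\mathcal E[\Psi]-1-E^{\rm TF}=\frac{3E^{\rm TF}}{2\pi\beta R^2}\,\mathcal H(\psi),\tag{2.1}$$
where
$$\mathcal H(\psi)=\varepsilon^{-1}\langle\psi,\mathcal N\psi\rangle+X(\psi),\qquad X(\psi)=\int|\psi|^4-2\beta\int a|\psi|^2+\beta\int a_+^2 .$$
Set $\Xi^{\rm LLL}=R^{-1}$ and $\Xi^{\rm GP}=R^{-1}+\varepsilon R+\varepsilon^2R^2$. Then $\Xi^\#\asymp R^2\mathcal D^\#$.

### 2.2 Wigner functions

Let $\mathcal L$ be the space of polynomially bounded functions $f(z)e^{-\pi|z|^2/2}$ with $f$ entire. They satisfy $|u(x)|^2\le C\int_{B(x,1)}|u|^2$. The projection $P$ onto $\mathcal L\cap L^2$ has kernel $K(z,z')=e^{\pi z\bar z'-\pi(|z|^2+|z'|^2)/2}$, of modulus $e^{-\pi|z-z'|^2/2}$, and it reproduces $\mathcal L$.

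Write $x\wedge y=\operatorname{Im}(\bar xy)$ and $T_bu(z)=e^{i\pi b\wedge z}u(z-b)$. Inner products are antilinear in the first slot. We use the standard identities
$$T_bT_{b'}=e^{i\pi b\wedge b'}T_{b+b'},\qquad Pe^{-2\pi ik\cdot x}P=e^{-\pi|k|^2/2}T_{ik}P .\tag{2.2}$$
We also use Moyal's identity: $\int T_{ik}\otimes T_{-ik}\,dk$ is the flip on $(\mathcal L\cap L^2)^{\otimes2}$.

For $u,v\in\mathcal L\cap L^2$ define $W(u,v)\in L^2$ by $\widehat W(u,v)(k)=\langle u,T_{ik}v\rangle$. The function $W(u)=W(u,u)$ is real. By (2.2),
$$\bar uv=\Gamma*W(u,v),\qquad \hat\Gamma=e^{-\pi|k|^2/2}.$$
With $K_z=K(\cdot,z)$ we have $u=\int u(z)K_z\,dz$ and
$$\langle K_z,T_{ik}K_{z'}\rangle=e^{-i\pi k\cdot(z+z')-i\pi z\wedge z'}e^{-\pi|ik+z'-z|^2/2}.$$
Integrating this against a Schwartz function of $k$ gives a kernel that decays rapidly in both $z+z'$ and $z-z'$. Since $W(T_xu,T_xv)=W(u,v)(\cdot-x)$, we get for every $N$
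$$\Big|\int\phi(y-x)W(u,v)(y)\,dy\Big|\le C_{N,\phi}\,(\langle\cdot\rangle^{-N}*|u|)(x)\,(\langle\cdot\rangle^{-N}*|v|)(x),\tag{2.3}$$
where $C_{N,\phi}$ is a Schwartz seminorm of $\phi$.

The same kernel defines $W(u,v)\in\mathcal S'$ for all $u,v\in\mathcal L$. This definition is continuous under locally uniform convergence with a common polynomial bound. Identities therefore extend to $\mathcal L$ by approximating $u$ with $P(1_{B_n}u)$.

Let $H^\sharp(k)=\int e^{2\pi ik\wedge k'}H(k')\,dk'$. This transform commutes with the action of $SL_2(\mathbb R)$, and $H^\sharp=\hat H$ for radial $H$.

**Lemma 4.** Let $u\in\mathcal L$ and $w=W(u)$.

(a) The distribution $S(p,k)=\hat w(p/2+k)\,\hat w(p/2-k)$ is invariant under $\sharp$ in $k$.

(b) For a real linear function $L$, $\;W(P(Lu),u)+W(u,P(Lu))=2Lw$.

*Proof.* We may assume that $u$ decays rapidly.

(a) With $\mathbf T_k=T_{ik}\otimes T_{-ik}$ we have $S(p,k)=\langle u\otimes u,(T_{ip/2}\otimes T_{ip/2})\mathbf T_k\,u\otimes u\rangle$. Also $\mathbf T_k\mathbf T_{k'}=e^{2\pi ik\wedge k'}\mathbf T_{k+k'}$. Hence $\mathbf T_k\circ\text{flip}=\int e^{2\pi ik\wedge k'}\mathbf T_{k'}\,dk'$. The flip fixes $u\otimes u$, which proves the claim.

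(b) Differentiate $T_{it\xi}T_{ik}T_{it\xi}=T_{i(k+2t\xi)}$ at $t=0$ and use (2.2). ∎

### 2.3 The certificate

Put $F=g-f+\hat f$. Then $F\ge0$, $F+\hat F=2g$, and $F=0$ on $\Lambda\setminus\{0\}$. The dual lattice is $i\Lambda$, so Poisson summation gives $F(0)=\beta$.

As a function of $t=(1+|k|^2)^{-1}$, extended by zero to $t\le0$, $F$ is smooth and nonnegative. It is positive at $t=1$. By (B), for any prescribed $M$,
$$F=|m|^2,\qquad m:\mathbb R^2\to\mathbb R^2\ \text{radial},\qquad |\partial^\alpha m|\le C\langle k\rangle^{-M}\quad(|\alpha|\le M).$$
Call a function *rapid* if its Schwartz seminorms are finite up to a sufficiently high order. Our estimates use only finitely many seminorms, so we fix $M$ large once and for all. Put $\mu=\check m$ and $m_0=m(0)$, so that $|m_0|^2=\beta$.

Fix a radial Schwartz probability density $\chi$, positive on $\overline{B_1}$, with $\hat\chi$ supported in $\{|k|<1,\ F>\beta/2\}$. The function $\chi_0$ of Theorem 1 is its rescaling.

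For $u\in\mathcal L\cap L^2$, $w=W(u)$, bounded $b$ and even rapid $H$, define
$$B[b,H]=\iint b(c)\,\check H(h)\,w(c+\tfrac h2)\,w(c-\tfrac h2)\,dc\,dh .$$
Lemma 4(a) gives $B[b,H]=B[b,H^\sharp]$.

**Lemma 5.** We have $B[1,F]=\int|u|^4$. There are even rapid functions $n_{ij}$ such that
$$B[b,\partial_{ij}F]=B[b,m\cdot n_{ij}],\qquad (m\cdot n_{ij})(0)=-2\pi\beta\,\delta_{ij}.$$

*Proof.* Write $H\sim H'$ if $B[b,H]=B[b,H']$ for all $b$. The following functions change sign under $\sharp$, and so are $\sim0$:
$$F-g,\qquad (2\pi|k|^2-1)g,\qquad (Qk)\cdot\nabla(F-g)\quad(Q\text{ traceless}).$$
In particular $B[1,F]=B[1,g]=\int g|\hat w|^2=\int|u|^4$.

For a unit vector $e$ write $(k\wedge e)^2=\frac12|k|^2+k\cdot Qk$ with $Q$ traceless. Then
$$\partial_e^2F\sim(\partial_e^2F)^\sharp=4\pi^2(k\wedge e)^2(F-2g)\sim4\pi^2(k\wedge e)^2F-2\pi F+4\pi(Qk)\cdot\nabla F .$$
Since $F=|m|^2$, the last function has the form $m\cdot n$ with $n$ even and rapid. Its value at $0$ is $-2\pi\beta$. Now polarize in $e$. ∎

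## 3. A weighted sum of squares

### 3.1 The weight

Fix a smooth $\zeta>0$ with $\zeta(t)\ge t$, such that $\zeta(t)=t$ for $t\ge1$ and $\zeta(t)=|t|^{-3}$ for $t\le-1$. For $1\le\ell\le R$ put
$$\sigma=\frac\ell R\,\zeta\Big(\frac{Ra}\ell\Big)\ge a_+,\qquad \eta(x)=\frac1{\ell+\big||x|-R\big|}.$$
The quadratic polynomial $t=Ra/\ell$ satisfies $|\nabla^jt|\le C\eta^j\langle t\rangle$. Consequently, uniformly in $\ell$ and $R$,
$$|\partial^\alpha\sigma|\le C_\alpha\eta^{|\alpha|}\sigma,\qquad \frac{\sigma(y)}{\sigma(x)}\le C\langle x-y\rangle^8,\qquad\frac{\eta(y)}{\eta(x)}\le C\langle x-y\rangle .\tag{3.1}$$
We have $\sigma\eta\le C/R$, and $dx=\pi R^2\,da$ for radial integrals. So, with constants depending on $\ell$,
$$\int\eta^4\sigma^2+\int(\sigma^2-a_+^2)+\int(\sigma-a)\sigma\le\frac CR,\qquad \int\eta^2\sigma+\int(\sigma-a_+)\le C\log(2R).\tag{3.2}$$

Call $p>0$ *tempered* if $p(y)\le C\langle x-y\rangle^Cp(x)$. Write $b\in S(p)$ if $|\partial^\alpha b|\le C_\alpha\eta^{|\alpha|}p$ for all $\alpha$. If $p$ is tempered, the order-$n$ Taylor remainder of $b(c+y)$ at $c$, together with its derivatives in $c$ and $y$, is then $O(p(c)\eta(c)^n\langle y\rangle^C)$.

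Put $v^\star=\langle\cdot\rangle^{-12}*|v|$. Then $v^\star$ is tempered, $v^{\star\star}\le Cv^\star$ and $\sigma^\star\le C\sigma$. For bounded $u\in\mathcal L$ let $U=(|u|^2)^\star$, so that $|u|^2\le CU$. By (2.3), $|\phi*w|\le C_\phi U$ for rapid $\phi$.

Using a partition of unity and applying this bound in each variable, we get for tempered $p$
$$\Big|\int bw\Big|\le C\int pU,\qquad\Big|\iint k(c,h)\,w(c+\tfrac h2)w(c-\tfrac h2)\Big|\le C\int pU^2 .\tag{3.3}$$
Here $b$ and its derivatives are assumed to be $O(p)$. Likewise $k$ and its derivatives are assumed to be $O(p(c))$ times a rapidly decreasing function of $h$.

### 3.2 The identity

For $u\in\mathcal L\cap L^2$ define
$$Y=\sigma\cdot\big(\mu*(w/\sigma)\big),\qquad Z=Y-m_0\sigma,\qquad X_\sigma(u)=\int|u|^4-2\beta\int\sigma|u|^2+\beta\int\sigma^2 .$$
By (2.3), $|Y|\le CU$, so $Z\in L^2$. If $\hat\phi=n\cdot m$ with $n$ rapid, then
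$$\phi*(w/\sigma)=\hat\phi(0)+\check n*(Z/\sigma)=\hat\phi(0)+O(Z^\star/\sigma).\tag{3.4}$$

**Proposition 6.** Let $\ell$ be a sufficiently large absolute constant. For all $R\ge\ell$ and $u\in\mathcal L\cap L^2$,
$$U\le C(\sigma+Z^\star),\qquad\big|\chi*|u|^2-\sigma\big|\le C(Z^\star+\eta^2\sigma),\tag{3.5}$$
$$\big|X_\sigma(u)-\|Z\|_2^2\big|\le\tfrac12\|Z\|_2^2+C/R .\tag{3.6}$$

*Proof.* Constants are independent of $\ell$ until (3.2) is used at the end.

*Step 1: pointwise bounds.* Let $\phi=\chi*\Gamma$. Expanding $\sigma$ to first order in $\phi*(\sigma\cdot w/\sigma)$ gives
$$\chi*|u|^2=\sigma\,\phi*(w/\sigma)-\nabla\sigma\cdot(x\phi)*(w/\sigma)+O(\eta^2U).$$
Both $\phi$ and $x\phi$ have Fourier support where $m\ne0$, so (3.4) applies to them. Since $\int\phi=1$ and $\int x\phi=0$,
$$\chi*|u|^2=\sigma+O(Z^\star+\eta^2U).$$
As $|u|^2\le C\chi*|u|^2$, applying $\star$ gives $U\le C(\sigma+Z^\star+\ell^{-2}U)$. For large $\ell$ this proves (3.5).

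Let $\mathcal R=\int\eta^4(\sigma^2+U^2)$. Write $A\approx A'$ if $|A-A'|\le C(\mathcal R+\mathcal R^{1/2}\|Z\|_2)$.

*Step 2: linear terms.* For $b\in S(\eta^2)$ we claim
$$\int b\sigma w\approx\int b\sigma^2.\tag{3.7}$$
Since $\mu$ is even, Taylor's formula and (3.3) give
$$\int b\sigma\,m_0\cdot Y=\int m_0\cdot\big(\mu*(b\sigma^2)\big)\frac w\sigma=\beta\int b\sigma w+O(\mathcal R).$$
The left side also equals $\beta\int b\sigma^2+\int b\sigma\,m_0\cdot Z$. This proves (3.7).

Next we expand to fourth order. For some constant $c_1$,
$$\Gamma*\sigma=\sigma+\frac{\Delta\sigma}{8\pi}+O(\eta^4\sigma),\qquad m_0\cdot\mu*\sigma^2=\beta\sigma^2+c_1\Delta(\sigma^2)+O(\eta^4\sigma^2),$$
and the derivatives of the remainders obey the same bounds. By (3.3), (3.7) and $\int\Delta(\sigma^2)=0$,
$$\int\sigma|u|^2\approx\int\sigma w-\frac1{8\pi}\int|\nabla\sigma|^2,\qquad\int\sigma\,m_0\cdot Y\approx\beta\int\sigma w.\tag{3.8}$$

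*Step 3: quadratic terms with a factor $m$.* For $b\in S(\eta^2)$ and real even rapid $n$ we claim
$$B[b,m\cdot n]\approx(m\cdot n)(0)\int b\sigma^2.\tag{3.9}$$
With $\nu=\check n$,
$$\int bY\cdot(\nu*w)=\iiint\frac{(b\sigma)(c+\xi)}{\sigma(c+\frac h2)}\;\mu(\xi-\tfrac h2)\cdot\nu(\xi+\tfrac h2)\;w(c+\tfrac h2)w(c-\tfrac h2)\,d\xi\,dh\,dc .$$
Expand the fraction in $(\xi,h)$. The rest of the integrand is invariant under $(\xi,h)\mapsto(-\xi,-h)$, so the first-order term integrates to zero. By (3.3) the integral equals $B[b,m\cdot n]+O(\mathcal R)$.

On the other hand, inserting $Y=Z+m_0\sigma$ and using $|\nu*w|\le CU$ gives
$$\int bY\cdot(\nu*w)\approx\int m_0\cdot\big(\nu*(b\sigma)\big)\,w\approx(m\cdot n)(0)\int b\sigma w .$$
Now (3.7) proves (3.9).

*Step 4: the square.* In the same way,
$$\|Y\|_2^2=\iiint\frac{\sigma(c+\xi)^2}{\sigma(c+\frac h2)\sigma(c-\frac h2)}\;\mu(\xi-\tfrac h2)\cdot\mu(\xi+\tfrac h2)\;w(c+\tfrac h2)w(c-\tfrac h2).$$
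The Taylor terms of orders one and three integrate to zero by the same symmetry. The fourth-order remainder contributes $O(\mathcal R)$. With $\xi^\pm=\xi\pm h/2$ and summation over $i,j$, the second-order term of the fraction is
$$\frac{\partial_{ij}(\sigma^2)}{4\sigma^2}\big(\xi^+_i\xi^+_j+\xi^-_i\xi^-_j\big)-\frac{\partial_{ij}\sigma}{2\sigma}h_ih_j .$$
Multiplication by $x_ix_j$ corresponds to $-\partial_{ij}/4\pi^2$ on the Fourier side. Hence
$$\|Y\|_2^2=B[1,F]+\frac1{8\pi^2}\Big(B\Big[\frac{\partial_{ij}\sigma}\sigma,\partial_{ij}F\Big]-B\Big[\frac{\partial_{ij}(\sigma^2)}{\sigma^2},m\cdot\partial_{ij}m\Big]\Big)+O(\mathcal R).$$
Apply Lemma 5 and (3.9), and use $\int\partial_{ij}(\sigma^2)=0$. This gives
$$\|Y\|_2^2\approx\int|u|^4+\frac\beta{4\pi}\int|\nabla\sigma|^2.\tag{3.10}$$

*Step 5: cancellation.* The gradient terms from (3.8) and (3.10) cancel in $X_\sigma$. Thus
$$X_\sigma(u)\approx\|Y\|_2^2-2\int\sigma\,m_0\cdot Y+\beta\int\sigma^2=\|Z\|_2^2 .$$
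By (3.5), $\mathcal R\le C\int\eta^4\sigma^2+C\ell^{-4}\|Z\|_2^2$. Fix $\ell$ large and use (3.2). ∎

From now on $\ell$ is fixed. Put $D(u)=\|Z\|_2^2+R^{-1}$. We have
$$X(u)=X_\sigma(u)+2\beta\int(\sigma-a)|u|^2-\beta\int(\sigma^2-a_+^2).$$
So (3.2) and Proposition 6 give
$$X(u)\ge\tfrac12D(u)-C/R,\qquad\big\|\chi*|u|^2-a_+\big\|_2^2\le CD(u),\tag{3.11}$$
and also $X(u)\le CD(u)$ whenever $|u|^2\le C\sigma$.

### 3.3 Theorem 1 in the lowest Landau level

**Lemma 7.** Let $p=\sigma^{\pm1/2}$, let $u\in\mathcal L$ be bounded, and let $\phi$ be rapid. Then
$$\Big|\int\phi(y-x)\big[W(P(pu))-p^2W(u)\big](y)\,dy\Big|\le C_\phi\,(\eta^2p^2U)(x),$$
where $C_\phi$ is a Schwartz seminorm of $\phi$.

*Proof.* Translate $x$ to $0$. Write $p=p(0)+L+p_2$, with $L$ linear and $p_2$ the Taylor remainder. Expand $W(P(pu))$ sesquilinearly. By Lemma 4(b), the terms of orders zero and one sum to $(p(0)^2+2p(0)L)W(u)$. The prefactor is the first-order Taylor polynomial of $p^2$. All remaining terms satisfy the stated bound by (2.3). ∎

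Following [ABN], take $u_\tau=\sqrt\tau\,P(\sqrt\sigma\,\Theta)$ with $\frac12\le\tau\le2$. The Gaussian decay of $K$ gives $|(1-P)(\sqrt\sigma\Theta)|\le C\eta\sqrt\sigma$, and so $|u_\tau|^2\le C\sigma$. The function $|\Theta|^2-1$ is the Laplacian of a bounded periodic function. Therefore
$$\|u_1\|_2^2=\int\sigma|\Theta|^2-\|(1-P)(\sqrt\sigma\Theta)\|_2^2=\int\sigma+O\Big(\int\eta^2\sigma\Big)=\frac{\pi R^2}2+O(\log R).\tag{3.12}$$

The distribution $W(\Theta)$ is $\Lambda$-periodic with mean one, so $\mu*W(\Theta)=m_0$. Apply Lemma 7 with the test functions $y\mapsto\mu(x-y)\sigma(x)/\sigma(y)$, which are uniformly rapid around $x$. For $u_\tau$ this gives $Z=(\tau-1)m_0\sigma+O(\eta^2\sigma)$. Hence
$$X(u_\tau)\le CD(u_\tau)\le C\big(R^{-1}+(\tau-1)^2R^2\big).\tag{3.13}$$

The mass constraint holds for some $\tau=1+O(R^{-2}\log R)$. By (3.11) and (3.13), an LLL minimizer $u$ satisfies
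$$|X(u)|+D(u)\le C/R .\tag{3.14}$$
With (2.1) and (3.11), this proves the LLL estimates of Theorem 1.

For optimality, note that $\widehat{a_+}(k)=J_2(2\pi R|k|)/(\pi|k|^2)$ and that $\hat\chi=0$ for $|k|\ge1$. The Bessel asymptotics then give $\|\chi*|u|^2-a_+\|_2^2\ge\int_{|k|>1}|\widehat{a_+}|^2\ge c/R$. ∎

## 4. Pointwise rigidity

Let $\mathcal M$ be the orbit of $\Theta$ under constant phases, magnetic translations and rotations. We use two classical facts about theta functions (see [ABN]). First, $\Theta$ is a joint eigenfunction of the $T_\lambda$, $\lambda\in\Lambda$. Second, every bounded joint eigenfunction in $\mathcal L$ is a multiple of some $T_b\Theta$.

The group acting is four-dimensional, and the stabilizer of $\Theta$ is discrete and cocompact. A nonzero infinitesimal generator either moves a zero or is a pure phase, so it does not annihilate any $\theta\in\mathcal M$. By analyticity, restriction to the unit disc therefore embeds $\mathcal M$ as a compact four-manifold. The generators map $\theta$ to functions of size $O(\langle y\rangle^2)$. After a magnetic translation, it follows that
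$$|\theta-\theta'|(y)\le C\alpha\langle y-x\rangle^2,\qquad\alpha=\sup_{B(x,1)}|\theta-\theta'|,\qquad\theta,\theta'\in\mathcal M .\tag{4.1}$$
Moreover, $|\theta|$ and $|\theta'|$ differ by a rigid motion that is within $C\alpha$ of the identity on $B(x,10)$.

Choose a smooth cutoff $0\le\chi_1\le1$, equal to $1$ for $s\le4/3$ and to $0$ for $s\ge5/3$. Define the Schwartz function
$$q=\chi_1(s)(1-s)-(1-\chi_1(s))F .$$
It satisfies $q(0)=1$ and vanishes on $\Lambda\setminus\{0\}$. By (Q), its zeros lie on circles $s\in\{1,2,\dots\}$ and have order at most two. Also by (Q), on $\{s\le5/3\}$ we have $m=(1-s)\tilde m$ with $|\tilde m|\ge c$. Hence $q=n\cdot m$ with $n$ rapid.

For $u\in\mathcal L$ define the *defect*
$$e_u=\check q*W(u)-1 .$$
It vanishes when $u\in\mathcal M$. Taking $\hat\phi=\hat\chi\hat\Gamma/q\in C_c^\infty$, we get
$$|u|^2\le C\chi*|u|^2=C\phi*(1+e_u).\tag{4.2}$$

The integrality of the shells is also used in Cheng's classification on tori. The next lemma needs no periodicity.

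**Lemma 8.** If $u\in\mathcal L$ and $e_u=0$, then $u\in\mathcal M$.

*Proof.* By (4.2), $u$ is bounded. So $\phi*w$ is bounded for every Schwartz $\phi$. From $q\hat w=\delta_0$ we see that $\hat w=\delta_0$ on $\{s<1\}$, and that $\Sigma=\operatorname{supp}\hat w=-\Sigma$ lies in $\{s\in\mathbb Z\}$.

*Step 1: $e^{2\pi is}\hat w=\hat w$.* Let $\hat w_n$ be the part of $\hat w$ on the circle $s=n\ge1$. Then $w_n$ is bounded and $(s-n)^2\hat w_n=0$. For smooth $j$ it follows that
$$j(s)\hat w_n=j(n)\hat w_n+j'(n)(s-n)\hat w_n .$$
Take $j=J_0(2\pi t|k|)$, the multiplier of the mean over circles of radius $t$. These means of $w_n$ are uniformly bounded and $|j(n)|\le1$, whereas $j'(n)$ is unbounded as $t\to\infty$. Hence $(s-n)\hat w_n=0$, which proves the claim.

*Step 2: $\Sigma$ is discrete.* We have $s(p/2+k)-s(p/2-k)=\sqrt3\,p\cdot k$. By Step 1, the distribution of Lemma 4(a) satisfies $e^{2\pi i\sqrt3\,p\cdot k}S=S$. Its self-duality turns this into $S(p,k-i\sqrt3p)=S(p,k)$. Taking supports,
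$$k,k'\in\Sigma\ \Longrightarrow\ k+in\sqrt3\,(k-k')\in\Sigma\qquad(n\in\mathbb Z).\tag{4.3}$$
The second difference in $n$ of $s$ along this sequence is $6s(k-k')$, which must be an integer. So $\Sigma$ is uniformly discrete. Since all $\phi*w$ are bounded, $\hat w=\sum_{k\in\Sigma}c_k\delta_k$, with $c_0=1$.

For $k\in\Sigma$ and $|c|=1$, the Fourier transform of $|u-cT_{ik}u|^2$ equals $(2-2\operatorname{Re}cc_k)\delta_0$ near the origin. Convolve this nonnegative function with a nonnegative function of small Fourier support. We find that $|c_k|\le1$, and that $|c_k|=1$ makes $u$ an eigenfunction of $T_{ik}$.

*Step 3: the first circle has mass six.* The slice $p=0$ of $S$ is isolated, so $\sum|c_k|^2\delta_k$ is self-dual. On the upper half-plane, $\vartheta(\tau)=\sum|c_k|^2e^{2\pi is(k)\tau}$ therefore satisfies
$$\vartheta(\tau+1)=\vartheta(\tau),\qquad\vartheta(-1/(3\tau))=-i\sqrt3\,\tau\,\vartheta(\tau).$$
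So does $\vartheta_\Lambda=\sum_{k\in\Lambda}e^{2\pi is(k)\tau}$.

We now use Hecke's classical argument. With Dedekind's function $\eta_D$, the modulus of the holomorphic function $(\vartheta-\vartheta_\Lambda)/(\eta_D(\tau)\eta_D(3\tau))$ is invariant under both maps. It tends to zero at $i\infty$. Every orbit meets $\{|\operatorname{Re}\tau|\le\frac12,\ |\tau|^2\ge\frac13\}$, where $\operatorname{Im}\tau$ is bounded below. The maximum principle gives $\vartheta=\vartheta_\Lambda$. In particular $\sum_{s(k)=1}|c_k|^2=6$.

*Step 4: the first circle is a hexagon.* Let $k\ne k'$ be points of $\Sigma$ with $s=1$. Put $p=k-k'$ and suppose $s(p)<1$. Then $k=p/2+k_0$ with $k_0\perp p$ and $2|k_0|>\sqrt3|p|$. So one of the points $k\pm i\sqrt3p$ has $0<s<1$, contradicting (4.3).

The first circle thus contains at most six points of $\Sigma$, and six only if they form a regular hexagon. By Step 3 and $|c_k|\le1$, there are six, each with $|c_k|=1$. So $u$ is a joint eigenfunction for a rotated copy of $\Lambda$. Its mean density is $c_0=1$, hence $u\in\mathcal M$. ∎

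**Lemma 9.** Let $\theta\in\mathcal M$ and $v\in\mathcal L$ satisfy $\check q*\big(W(\theta,v)+W(v,\theta)\big)=0$. Then $v$ is tangent to $\mathcal M$ at $\theta$.

*Proof.* Tangent vectors solve the equation. So it suffices to show that the solution space has real dimension at most four.

Put $A=\widehat W(\theta,v)$ and $A'=\widehat W(v,\theta)=\overline{A(-\,\cdot)}$. The distribution $A$ determines $\bar\theta v$, and hence $v$. For $\lambda$ in a rotated copy $\Lambda'$ of $\Lambda$ we have $T_{i\lambda}\theta=c_\lambda\theta$ with $|c_\lambda|=1$. Thus
$$A(\lambda+k)=c_\lambda e^{-i\pi\lambda\wedge k}A(k),\qquad A'(\lambda+k)=c_\lambda e^{i\pi\lambda\wedge k}A'(k).$$
The equation reads $q(A+A')=0$. On $\{s<1\}$ it gives $A'=-A$, and then
$$q(\lambda+k)\sin(\pi\lambda\wedge k)\,A(k)=0\qquad\text{on }\{s<1\}.\tag{4.4}$$

Let $0<s(k)\le1/3$. Choose a shortest $\lambda$ making an angle in $(0,\pi/3]$ with $-k$. Then $s(\lambda+k)<1$ and $0<|\lambda\wedge k|\le2/3$, so $A$ vanishes near $k$. The disc $\{s\le1/3\}$ contains a fundamental cell. Hence $A$ is supported on $\Lambda'$ and is determined by its part at $0$.

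Since $A'=-A$ near $0$, that part is $i\hat p$ for a real polynomial $p$. For shortest $\lambda$, (4.4) gives $(2\lambda\cdot k+|k|^2)(\lambda\wedge k)\hat p=0$. So the top homogeneous part of $p$ is annihilated by every $\partial_\lambda\partial_{i\lambda}$, and hence by $\partial_z^2$ and $\partial_{\bar z}^2$. Therefore $p\in\operatorname{span}(1,x_1,x_2,|x|^2)$. ∎

**Proposition 10.** For each $N\ge0$ there is $C_N$ with the following property. If $u\in\mathcal L$ and $|e_u(y)|\le\alpha\langle y-x\rangle^N$ for all $y$, then some $\theta\in\mathcal M$ satisfies
$$|u-\theta|(y)\le C_N\,\alpha\,\langle y-x\rangle^{N+3}\qquad\text{for all }y .$$

*Proof.* Let $d(x)=\min_{\theta\in\mathcal M}\sup_{B(x,2)}|u-\theta|$, attained at $\theta_x$. Write $v^\circ(x)=\sup_y(1+|x-y|)^{-N}|v(y)|$, so that $v^\circ(y)\le(1+|x-y|)^Nv^\circ(x)$. By (4.2), $|u|+d\le C(1+e_u^\circ)^{1/2}$. In particular $d^\circ$ is finite. Summing (4.1) along unit steps from $x$ to $y$ gives
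$$|u-\theta_x|(y)\le C\,d^\circ(x)\,\langle y-x\rangle^{N+3}.\tag{4.5}$$

It remains to prove $d^\circ(x)\le Ce_u^\circ(x)$. Choose $y$ with $(1+|x-y|)^{-N}d(y)\ge\frac12d^\circ(x)$. Then $d^\circ(y)\le2d(y)$. So it suffices to prove $d(y)\le Ce_u^\circ(y)$ at points where $d^\circ(y)\le2d(y)$.

Suppose this fails. After translation there are $u_n$ with
$$d_n:=d_{u_n}(0)>0,\qquad d_{u_n}^\circ(0)\le2d_n,\qquad e_{u_n}^\circ(0)/d_n\to0 .$$
Since $d_n\le C(1+e_{u_n}^\circ(0))^{1/2}$, we have $e_{u_n}^\circ(0)\to0$. A subsequence of $u_n$ converges locally uniformly, with a common polynomial bound. The limit has zero defect, so by Lemma 8 it is some $\theta\in\mathcal M$. Thus $d_n\to0$, and the best approximants $\theta_n$ at the origin converge to $\theta$.

By (4.5), the functions $v_n=(u_n-\theta_n)/d_n$ have a common polynomial bound. Pass to a limit $v\in\mathcal L$. We have
$$e_{u_n}/d_n=\check q*\big(W(\theta_n,v_n)+W(v_n,u_n)\big),$$
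and the left side tends to zero. By Lemma 9, $v$ is tangent to $\mathcal M$. Move $\theta_n$ for time $d_n$ along the corresponding generator. The result is within $o(d_n)$ of $u_n$ on $B(0,2)$, contradicting the definition of $d_n$. ∎

**Corollary 11.** For $u\in\mathcal L\cap L^2$ put $V=Z^\star/\sigma+\eta^2$. Then $V$ is tempered and $\|\sigma V\|_2^2\le CD(u)$. For each $x$ there is $\theta_x\in\mathcal M$ with
$$\big|P(\sigma^{-1/2}u)-\theta_x\big|(y)\le CV(x)\langle y-x\rangle^C,\tag{4.6}$$
$$\big|\sigma(x)^{-1/2}u-\theta_x\big|(y)\le C(V+\eta)(x)\langle y-x\rangle^C.\tag{4.7}$$

*Proof.* The properties of $V$ follow from (3.1) and (3.2). Let $\tilde u=P(\sigma^{-1/2}u)$. Lemma 7, (3.4) and (3.5) give
$$|e_{\tilde u}|\le C(Z^\star+\eta^2U)/\sigma\le CV .$$
Proposition 10 now yields (4.6). For (4.7), write $\sigma(x)^{-1/2}u-\tilde u=P\big((\sigma(x)^{-1/2}-\sigma^{-1/2})u\big)$ and use (3.1) with $|u|^2\le C\sigma(1+V)$. ∎

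## 5. Theorem 1 for the Gross–Pitaevskii problem

### 5.1 The second-order functional

The projection $P_n$ onto $\{\mathcal N=n\}$ has kernel $L_n(\pi|z-z'|^2)K(z,z')$, where $L_n$ is the Laguerre polynomial. In $L^2(e^{-t}dt)$ one has $\sum_{n\ge1}L_n(t)/n=-\log t-\gamma_E$, with $\gamma_E$ Euler's constant. So $\mathcal G=\sum_{n\ge1}P_n/n$ has the kernel
$$-\big(\log(\pi|z-z'|^2)+\gamma_E\big)K(z,z'),$$
which is integrable with Gaussian decay. Put
$$j_u=\operatorname{Re}\big(|u|^2\bar u\;\mathcal G(|u|^2u)\big),\qquad J(u)=\int j_u\ge0 .$$

**Lemma 12.** For $u\in\mathcal L\cap L^2$ and $D=D(u)$,
$$\big|J(u)-\tfrac14\pi\gamma R^2\big|\le C\big(R+RD^{1/2}+\|u\|_\infty^2D\big).$$

*Proof.* Write $T_{ik}\Theta=c_k\Theta$ for $k\in i\Lambda$. Then $|\Theta|^2=\sum_k\bar c_ke^{-\pi|k|^2/2}e^{-2\pi ik\cdot x}$, and (2.2) gives
$$P\mathcal A^n(|\Theta|^2\Theta)=\sum_{k\in i\Lambda}(-i\sqrt\pi k)^ne^{-\pi|k|^2}\,\Theta .$$
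Since $P_n=\mathcal A^{*n}P\mathcal A^n/n!$, the periodic function $j_\Theta$ has mean $\gamma$. By the support condition on $\hat\chi$, we get $\chi*j_\theta\equiv\gamma$ for all $\theta\in\mathcal M$.

Where $V\le1$, (4.7) gives $|\chi*j_u-\gamma\sigma^3|\le C\sigma^3(V+\eta)$. Where $V>1$, we use $\sigma^3\le\sigma^3V$ and
$$|\chi*j_u|\le CU^3\le C\|u\|_\infty^2\sigma^2V^2 .$$
Now integrate, using $\int\sigma^3\eta\le CR$, $\int\sigma^3V\le CRD^{1/2}$ and $\int\sigma^3=\pi R^2/4+O(1)$. ∎

### 5.2 Matching bounds

Write $\Xi=\Xi^{\rm GP}$. If $\psi=u+\psi'$ with $u=P\psi$, then
$$\begin{aligned}\mathcal H(\psi)={}&X(u)+\varepsilon^{-1}\langle\psi',\mathcal N\psi'\rangle+4\operatorname{Re}\big\langle|u|^2u-\beta[a,P]u,\ \psi'\big\rangle\\&-2\beta\int a|\psi'|^2+\int\mathcal Q .\end{aligned}\tag{5.1}$$
Here $\mathcal Q=2|u|^2|\psi'|^2+(2\operatorname{Re}\bar u\psi'+|\psi'|^2)^2\ge\frac13|\psi'|^4$. The kernel of $P$ gives $\|[a,P]u\|_2\le CR^{-2}\|\langle x\rangle u\|_2$.

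*Upper bound.* Take $u=u_\tau$ and $\psi'=-2\varepsilon\,\mathcal G(|u|^2u)$. Then $|\psi'|\le C\varepsilon\sigma^{3/2}$ and $\|[a,P]u\|_2\le C$. By (3.12), the mass constraint holds for some $\tau=1+O(\varepsilon^2+R^{-2}\log R)$. From (5.1), (3.13) and Lemma 12,
$$\min\mathcal H\le X(u)-4\varepsilon J(u)+C(\varepsilon R+\varepsilon^2R^2)\le-\pi\gamma\varepsilon R^2+C\,\Xi .\tag{5.2}$$

*Lower bound.* Let $\psi$ be a minimizer and $D=D(u)$. By (3.14), $\mathcal H(\psi)\le C/R$. This gives $\|\langle x\rangle\psi\|_2\le CR^2$, and so $\|[a,P]u\|_2\le C$. It also gives $0\le\lambda'\le C$ in the Euler–Lagrange equation
$$\mathcal N\psi=\varepsilon\big(\lambda'-2|\psi|^2-2\beta(1-a)\big)\psi .\tag{5.3}$$
In our units, (L) reads $\|\psi\|_\infty^2\le C\varepsilon^{-1/2}$. Since $P$ is bounded on $L^\infty$, the same bound holds for $u$.

Put $y=\|\mathcal N^{1/2}\psi'\|_2\ge\|\psi'\|_2$. Since $a\le1$, (5.1) and Cauchy–Schwarz give
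$$\mathcal H(\psi)\ge X(u)+(\varepsilon^{-1}-2\beta)y^2-4\big(J(u)^{1/2}+C\big)y+\tfrac13\|\psi'\|_4^4 .\tag{5.4}$$
Minimizing in $y$ and using $J^{1/2}\le R+J/R$, the two middle terms are at least
$$-4\varepsilon J(u)\,(1+C\varepsilon+C/R)-C\varepsilon R .$$
Then (3.11) and Lemma 12 give
$$\mathcal H(\psi)\ge-\pi\gamma\varepsilon R^2+\tfrac12D+\tfrac13\|\psi'\|_4^4-C\big(\Xi+\varepsilon RD^{1/2}+\varepsilon^{1/2}D\big).$$
For small $\varepsilon$, the last two errors are at most $\frac14D+C\,\Xi$. Comparing with (5.2),
$$\min\mathcal H=-\pi\gamma\varepsilon R^2+O(\Xi),\qquad D+\|\psi'\|_4^4\le C\,\Xi .\tag{5.5}$$
By (2.1), this is the energy expansion in Theorem 1.

*Density.* We have $\mathcal H(\psi)-X(u)\le C/R$. So (5.4), Lemma 12 and (5.5) give
$$\|\psi'\|_2^2\le y^2\le C\varepsilon^2(J(u)+1)+C\varepsilon/R\le C\,\Xi .\tag{5.6}$$
By (3.5), $\big||\psi|^2-|u|^2\big|\le C(|\psi'|+|\psi'|^2+Z^\star)$. The squared $L^2$ norm of the right side is $O(\Xi)$. With (3.11), this completes the proof of Theorem 1. ∎

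## 6. Crystallization

**Proof of Theorem 2.** Let $\psi$ be the rescaled minimizer, $u=P\psi$ and $\Xi=\Xi^\#$. The hypothesis makes $\Xi\log R$ small, so the preceding estimates apply. Fix $t<t_1<t_2<1$, and let constants depend on them. On $B_{t_2R}$ we have $\sigma=a\ge c$ and $\eta\le C/R$.

*Local approximation.* By (3.14) or (5.5), $D(u)\le C\,\Xi$. Since $V$ is tempered, Corollary 11 gives
$$\sum_{j\in\mathbb Z^2\cap B_{t_2R}}V(j)^2\le C\,\Xi .\tag{6.1}$$
Also $\|u\|_\infty\le C$, by (3.5).

In the GP case, (5.3), (L) and (5.6) give $\|\mathcal N\psi'\|_{L^2(B(j,3))}\le C\varepsilon^{1/2}\le C\,\Xi^{1/2}$. Apply the interior elliptic estimate after a magnetic translation, and use (5.6) again. This shows $|\psi'|\le C\,\Xi^{1/2}$ on $B(j,2)$. In both cases, (4.7) therefore yields
$$\big|a(j)^{-1/2}\psi-\theta_j\big|\le C\,\Xi^{1/2}\qquad\text{on }B(j,2).\tag{6.2}$$

*Gluing.* Write $|\theta_j|=|\Theta|\circ\Phi_j$, with $\Phi_j$ an orientation-preserving rigid motion. It is determined up to left composition with the discrete group of such motions that preserve $\Lambda$.

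Let $|j-j'|\le4$. By (4.6) and the statement following (4.1), there is an element $\iota_{jj'}$ of this group with
$$|\Phi_j-\iota_{jj'}\Phi_{j'}|\le CV(j)\qquad\text{on }B(j,10).$$
Every $V(j)$ is small, by (6.1). So the $\iota_{jj'}$ are unique, and hence satisfy the cocycle relation. A disc is simply connected, so we can choose the $\Phi_j$ with all $\iota_{jj'}=1$ on a neighbourhood of $B_{t_1R}$.

Take a smooth periodic partition of unity $\zeta_j$ subordinate to the discs $B(j,1)$, and set $y=\sum\zeta_j\Phi_j$. On $B(j,2)$,
$$|y-\Phi_j|+|\nabla y-\nabla\Phi_j|\le CV(j).$$
By (6.1) and (R), there is $Q\in SO(2)$ with $\|\nabla y-Q\|_{L^2(B_{t_1R})}\le C\,\Xi^{1/2}$. Each $\nabla\Phi_j$ is constant, so also $\|\nabla y-Q\|_{L^\infty(B_{t_1R})}\le C\,\Xi^{1/2}$.

Choose $\Phi(x)=Qx+b$ so that $y-\Phi$ has mean zero on $B_{t_1R}$. The standard potential estimate on a disc gives
$$|y(x)-\Phi(x)|\le C\int_{B_{t_1R}}\frac{|\nabla y(x')-Q|}{|x-x'|}\,dx'\le C(\Xi\log R)^{1/2}.$$
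Here we used the $L^\infty$ bound for $|x-x'|\le1$ and Cauchy–Schwarz elsewhere.

*Conclusion.* Thus $|\Phi_j-\Phi|\le C\kappa$ on $B(j,2)$ whenever $|j|\le tR+1$. Since $|\Theta|$ is Lipschitz, (6.2) gives the uniform estimate. Each $\theta_j$ has simple zeros on $\Phi_j^{-1}\Lambda$ and satisfies $|\theta_j|\ge c\operatorname{dist}(\cdot,\Phi_j^{-1}\Lambda)$. The assertions about zeros follow from (6.2) and homotopy invariance of the degree. ∎

**Proof of Theorem 3.** Choose $t<1$ with $\operatorname{supp}\varphi\subset B_t$. The rescaled LLL minimizer satisfies $\Delta\log|u|=2\pi\big(\sum_{u(z)=0}\delta_z-1\big)$. Therefore
$$\sum_{u(z)=0}\varphi(z/R)=R^2\int\varphi+\frac1{2\pi}\int\Delta\varphi(x)\,\log|u(Rx)|\,dx .$$

By (6.2) and Cauchy's estimates, $|u|\ge c\min\big(1,\operatorname{dist}(\cdot,u^{-1}(0))\big)$ on $B_{tR}$. So $1/|u|$ has uniformly bounded integrals over unit discs there, as does $1/|\Theta\circ\Phi|$. Now use Theorem 2 and the inequality $|\log A-\log B|\le|A-B|(A^{-1}+B^{-1})$. They allow us to replace $\log|u|$ by
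$$\tfrac12\log a+\log|\Theta\circ\Phi|$$
in the last integral, with an error $O(\kappa)$.

The function $\log|\Theta\circ\Phi|$ is periodic and locally integrable, and $\int\Delta\varphi=0$. It therefore contributes $O(1/R)$. Finally, $\Delta\log(1-|x|^2)=-4(1-|x|^2)^{-2}$ and $R^2=r^2/\pi$. ∎

## References

[ABD] A. Aftalion, X. Blanc, J. Dalibard, *Vortex patterns in a fast rotating Bose–Einstein condensate*, Phys. Rev. A 71 (2005), 023611.

[ABN] A. Aftalion, X. Blanc, F. Nier, *Lowest Landau level functional and Bargmann spaces for Bose–Einstein condensates*, J. Funct. Anal. 241 (2006), 661–702.

[B] J.-M. Bony, *Sommes de carrés de fonctions dérivables*, Bull. Soc. Math. France 133 (2005), 619–639.

[Ch] Q. Cheng, *The Abrikosov ratio in the lowest Landau level: sharp values, rigidity, and stability*, arXiv:2612.12459.

[DS] G. Di Fratta, V. V. Slastikov, *The triangular Abrikosov constant and the Thomas–Fermi Γ-limit of rotating Bose–Einstein condensates*, arXiv:2611.17543.

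[FJM] G. Friesecke, R. D. James, S. Müller, *A theorem on geometric rigidity and the derivation of nonlinear plate theory from three-dimensional elasticity*, Comm. Pure Appl. Math. 55 (2002), 1461–1506.

[Ha] F. D. M. Haldane, *Self-duality and long-wavelength behavior of the Landau-level guiding-center structure function, and the shear modulus of fractional quantum Hall fluids*, arXiv:1112.0990.

[NR] D.-T. Nguyen, N. Rougerie, *Thomas–Fermi profile of a fast rotating Bose–Einstein condensate*, arXiv:2201.04418 (version of June 2024).

[O] OpenAI, *An atomic certificate for triangular-lattice universal optimality*, preprint, September 2026, github.com/openai/math.

[WBP] G. Watanabe, G. Baym, C. J. Pethick, *Landau levels and the Thomas–Fermi structure of rapidly rotating Bose–Einstein condensates*, Phys. Rev. Lett. 93 (2004), 190401.
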